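\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\De{\Delta}
\newcommand\s{\sigma}
\newcommand\om{\omega}
\newcommand\eps{\epsilon}
\newcommand\oo{\infty}
\newcommand\pd{\partial}
\newcommand\sm{\setminus}
\newcommand\ol{\overline}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\EE{{\mathbb E}}
\newcommand\sG{{\mathcal G}}
\newcommand\sP{{\mathcal P}}
\newcommand\lf{\lambda_{\mathrm f}}
\newcommand\mumin{\mu_{\min}}
\newcommand\re{\mathrm e}

\begin{document}
\title[Sharp bounds on connective constants]{Sharp lower bounds on connective constants of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be the connective constant of an infinite, connected,
$\De$-regular, vertex-transitive, simple graph. Grimmett and Li proved that
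$\mu\ge\sqrt{\De-1}$, and conjectured that $\mu\ge\frac12(1+\sqrt5)$ when
$\De=3$. We prove this conjecture, under a condition of edge-connectivity that
is weaker than transitivity. For general $\De$, we show that $\mu\ge\De/2$, and
that the infimum of $\mu$ over all such graphs is $\De-\De^{1/2+o(1)}$.
\end{abstract}

\keywords{Self-avoiding walk, connective constant, cubic graph, golden mean,
vertex-transitive graph, loop-erased random walk}
\subjclass[2020]{05C30, 82B20}
\maketitle

\section{Introduction}\label{sec:intro}

On an infinite vertex-transitive graph $G$, the number of $n$-step self-avoiding
walks (SAWs) from a fixed vertex grows exponentially, at a rate $\mu(G)$ known
as the \emph{connective constant} (see \cite{jmh,ms}). This paper is concerned with
how small $\mu(G)$ can be when the degree of $G$ is prescribed.
Write $\sG_\De$ for the class of infinite, connected, $\De$-regular,
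vertex-transitive, simple graphs. Grimmett and Li \cite{GL15} showed that
$\sqrt{\De-1}\le\mu(G)\le\De-1$ for $G\in\sG_\De$.

Our main theorem improves their lower bound for every $\De\ge3$.

\begin{theorem}\label{thm:main}
Let $\De\ge3$ and $G\in\sG_\De$.
\begin{itemize}
\item[(a)] If $\De=3$, then $\mu(G)\ge\phi:=\frac12(1+\sqrt5)$.
\item[(b)] $\mu(G)\ge\De/2$.
\item[(c)] $\mu(G)\ge\De-c\sqrt\De\log\De$, where $c$ is an absolute constant.
\end{itemize}
\end{theorem}

Part (a) is best possible, since the ladder has connective constant $\phi$
(see \cite{AJ}). It is the golden mean conjecture of Grimmett and Li
\cite[Question 1.1]{GL20}. Part (b) shows that the lower bound of \cite{GL15} is
strict for $\De\ge3$, which answers a question in that paper.
The correction term in part (c) is optimal up to a factor of order
$\sqrt{\log\De}$. This answers the question of \cite[Sect.\ 2.2]{GLsurvey}
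about the behaviour of the least connective constant as $\De\to\oo$.

Section \ref{sec:notation} contains the notation. In Section \ref{sec:basic},
the connective constant of a general graph is bounded below by half its
edge-connectivity, and part (b) is deduced. Stronger forms of parts (a) and (c)
are stated and discussed in Section \ref{sec:regular}, and are proved in
Section \ref{sec:proofs}.

To our knowledge, $\sqrt{\De-1}$ was until now the best lower bound valid
throughout $\sG_\De$. It was improved for non-amenable graphs, in terms of the
spectral radius, in \cite[Thm 6.2]{GL17}. The inequality $\mu\ge\phi$ was known
for several subclasses of $\sG_3$: graphs with a transitive height function,
topologically locally finite planar graphs, and two-ended Cayley graphs
\cite{GL20}; all two-ended graphs \cite{GW}; and the three-generator Cayley graphs
of Grigorchuk groups \cite{G26,GL20}. The bounds $1.529$ and $1.513$ for cubic
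graphs of girth $3$ and $4$, respectively, are proved in \cite{GL20}.

\section{Notation}\label{sec:notation}

Graphs have no loops and have bounded degrees. They may have parallel edges
unless they are described as \emph{simple}. A \emph{SAW} is a walk with no
repeated vertex, and two SAWs with different edges are distinct.
A \emph{cycle} is regarded as a subgraph, without orientation or starting point;
a pair of parallel edges is a cycle. A \emph{cubic} graph is a $3$-regular graph.

Let $G=(V,E)$ be infinite and connected. We write $\Sigma_n(v)$ for the set of
$n$-step SAWs from $v$, and $\s_n(v)=|\Sigma_n(v)|$. The number
\[
\ol\mu(G):=\limsup_{n\to\oo}\s_n(v)^{1/n}
\]
is the same for all $v\in V$, by \cite[Thm 3.2(a)]{GL15}. If $G$ is
vertex-transitive, the $\limsup$ is a limit \cite{jmh}, and is denoted $\mu(G)$.
Let
\[
\mumin(\De)=\inf\{\mu(G):G\in\sG_\De\}.
\]

For a set $S$ of vertices, $\pd S$ is the set of edges with exactly one endpoint
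in $S$. As in \cite{GL15}, we put
\[
\lf(G)=\min\{|\pd S|: S\subseteq V \text{ is finite and non-empty}\}.
\]
A finite graph $H$ with at least two vertices is \emph{$k$-edge-connected} if
$|\pd S|\ge k$ for every non-empty proper subset $S$ of its vertices.
For such $S$, the graph $H/S$ is formed by identifying the vertices of $S$ and
discarding the edges between them. It is $k$-edge-connected whenever $H$ is.

Given $v\in V$ and $n\ge1$, let $G_n$ be the finite graph obtained from $G$
by identifying in this way all vertices at distance greater than $n$ from $v$.
The resulting vertex is called $t$. Since one side of any cut of $G_n$ is a finite
subset of $V$, the graph $G_n$ is $\lf(G)$-edge-connected.
A SAW of $G_n$ that ends at $t$ is a SAW of $G$ with the same edges.

\section{Basic facts for general graphs}\label{sec:basic}

The next theorem is due to Mader \cite{Mader} for finite graphs, and the
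infinite version is found in \cite[Lemma 3.3]{BW}. It is used also in \cite{GL15}.

\begin{theorem}[\cite{BW}]\label{thm:conn}
If $G\in\sG_\De$, then $\lf(G)=\De$.
\end{theorem}

Together with the following result, this implies Theorem \ref{thm:main}(b).

\begin{theorem}\label{thm:half}
Every infinite, connected graph $G$ satisfies $\ol\mu(G)\ge\frac12\lf(G)$.
\end{theorem}

Equality holds when each edge of $\ZZ$ is replaced by $m$ parallel edges,
in which case $\lf=2m$ and $\mu=m$. The proof uses the theorem of Tutte
\cite{Tutte} and Nash-Williams \cite{NW} that a finite $2k$-edge-connected
graph has $k$ edge-disjoint spanning trees. The concavity argument is borrowed
from pipage and swap rounding \cite{AS,CVZ}.

\begin{proof}[Proof of Theorem \ref{thm:half}]
Let $k=\lf(G)$, $v\in V$, and $n\ge1$. For a vector $p=(p_e)$ of non-negative
weights on the edges of $G_n$, let
\[
F(p)=\sum_{\om}\prod_{e\in\om}p_e,
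\]
where the sum is over all SAWs of $G_n$ from $v$ to $t$. Let $\sP$ be the finite set
of vectors $k^{-1}(1_{T_1}+\dots+1_{T_k})$, where the $T_i$ are spanning trees of
$G_n$, not necessarily distinct. We show first that $F\ge1$ on $\sP$.

Among the points of $\sP$ that minimize $F$, choose $p$ with greatest Euclidean
norm, and let $T_1,\dots,T_k$ be corresponding trees. Suppose that two of them
differ, say $e\in T_1\sm T_2$. The path of $T_2$ between the endpoints of $e$
contains an edge $e'$ joining the two components of $T_1-e$.
Both $T_1-e+e'$ and $T_2-e'+e$ are spanning trees, whence the points
$p^\pm=p\pm k^{-1}(1_e-1_{e'})$ lie in $\sP$.
The polynomial $F$ is affine in each variable and has non-negative coefficients,
and so it is concave on the segment between $p^-$ and $p^+$.
Thus $p^-$ and $p^+$ are minimizers also. One of them has greater norm than $p$,
a contradiction. Hence all the $T_i$ are equal, and $F(p)=1$.

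On doubling every edge of $G_n$, we obtain a $2k$-edge-connected graph.
By the theorem of Tutte and Nash-Williams, some $p\in\sP$ has $p_e\le2/k$ for
all $e$. Therefore,
\[
\sum_{\ell>n}\s_\ell(v)(2/k)^\ell\ge F(p)\ge1 .
\]
Since $n$ is arbitrary, the series $\sum_\ell\s_\ell(v)(2/k)^\ell$ diverges, and
$\ol\mu(G)\ge k/2$.
\end{proof}

\section{Connective constants of regular graphs}\label{sec:regular}

We consider cubic graphs first. By Theorem \ref{thm:conn}, part (a) of
Theorem \ref{thm:main} is a special case of the next theorem, in which no
symmetry is assumed.

\begin{theorem}\label{thm:cubic}
Let $G$ be an infinite, connected, cubic graph with $\lf(G)=3$. Then
$\ol\mu(G)\ge\phi$. In particular, $\mumin(3)=\phi$.
\end{theorem}

The hypothesis cannot be relaxed to $\lf\ge2$. If alternate edges of $\ZZ$
are doubled, the resulting cubic graph has $\lf=2$ and $\mu=\sqrt2$.

Theorem \ref{thm:cubic} is a consequence of an inequality for finite graphs.
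Throughout the rest of the paper, $x=1/\phi$, so that
\begin{equation}\label{eq:x}
x+x^2=1,\qquad \phi-1=x,\qquad \phi^2-1=\phi .
\end{equation}
A \emph{network} is a finite $3$-edge-connected graph $N$ with a distinguished
vertex $t$, such that every other vertex has degree $3$. We write $U$ for the set
of vertices other than $t$. A cycle $C$ through $t$ has \emph{weight} $x^{m(C)}$,
where $m(C)$ is the number of its vertices in $U$. For a non-empty set $A$ of edges
incident to $t$, let $Z_N(A)$ be the total weight of the cycles that contain
every edge of $A$.

\begin{theorem}\label{thm:network}
Let $N$ be a network, and let $A$ be a set of edges incident to $t$.
Then $Z_N(A)\ge x$ if either
\begin{itemize}
\item[(a)] $|A|=2$ and $t$ has degree $3$, or
\item[(b)] $|A|=1$.
\end{itemize}
\end{theorem}

Part (a) says that a piece of a $3$-edge-connected cubic graph which is attached by
three edges carries at least as much SAW weight as a single vertex.
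There is equality when the piece is a triangle, since $x^2+x^3=x$. This last
identity is the reason why $\phi$ is the fixed point of the Fisher transformation,
as observed in \cite{GL13}. We prove Theorem \ref{thm:network} by induction,
using two standard operations on cubic graphs: contraction of one side of a
$3$-edge-cut, and removal of an edge (see, for example, \cite{LYZ}).
The key step is to average over the choice of the edge to be removed.

We turn to graphs of large degree. The next theorem contains
Theorem \ref{thm:main}(c).

\begin{theorem}\label{thm:large}
There exists an absolute constant $c$ such that, for $\De\ge3$,
\[
\De-\mumin(\De)\le c\sqrt\De\log\De .
\]
Furthermore, $\De-\mumin(\De)\ge(1-o(1))\sqrt{\De\log\De}$ as $\De\to\oo$.
\end{theorem}

The first inequality is proved by comparing SAWs with loop-erased random walk.
The second is obtained from the Cartesian product of $\ZZ$ with the complete graph
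$K_{\De-1}$, which is the ladder when $\De=3$.

Some questions are left open. We have not found the exact value of $\mumin(\De)$ for
any $\De\ge4$, nor closed the gap of order $\sqrt{\log\De}$ in
Theorem \ref{thm:large}; we expect the second inequality there to be the correct
one. We have not shown that the ladder is the only member of $\sG_3$ with $\mu=\phi$.
Finally, it is asked in \cite{GL15} whether $\mu\ge\sqrt{\De-1}$ for
vertex-transitive graphs with parallel edges and $\De\ge5$.
Theorem \ref{thm:half} gives a positive answer only when $\lf\ge2\sqrt{\De-1}$.

\section{Proofs of Theorems \ref{thm:cubic}--\ref{thm:large}}\label{sec:proofs}

We begin with three lemmas about a network $N$. A set $S\subseteq U$ is called
\emph{reducible} if $S\ne U$, $|S|\ge2$, and $|\pd S|=3$.

\begin{lemma}\label{lem:contract}
Let $S$ be reducible, and assume that Theorem \ref{thm:network}(a) holds for
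networks with fewer vertices than $N$. Then $N/S$ is a network with fewer vertices
than $N$, and $Z_N(A)\ge Z_{N/S}(A)$ for every non-empty set $A$ of edges
incident to $t$.
\end{lemma}

\begin{proof}
The first assertion is immediate. Let $N'$ be obtained from $N$ by identifying all
vertices outside $S$, and let the new vertex be distinguished. Then $N'$ is a
network whose distinguished vertex has degree $3$, and it has fewer vertices than
$N$ since $S\ne U$.

Consider a cycle of $N/S$ containing $A$. If it avoids the contracted vertex, it
is a cycle of $N$ with the same weight. Otherwise, it contains two edges
$g,g'\in\pd S$, and it may be completed to a cycle of $N$ by any SAW within $S$
between the endpoints of $g$ and $g'$ in $S$. These SAWs correspond to the cycles of
$N'$ containing $g$ and $g'$. On summing over them, the factor $x$ of the contracted
vertex is replaced by $Z_{N'}(\{g,g'\})\ge x$. No cycle of $N$ arises twice.
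\end{proof}

Suppose now that $N$ is simple. For an edge $g$, let $N\ominus g$ be obtained by
deleting $g$ and then suppressing each endpoint of $g$ that lies in $U$ (that is,
replacing this vertex and its two remaining edges by a single edge).
An edge $e\ne g$ incident to $t$ is identified with the edge of $N\ominus g$ that
contains it. We call $g$ \emph{removable} if either $t$ has degree at least $4$,
or $g$ is not incident to $t$.

\begin{lemma}\label{lem:remove}
If $N$ is simple and has no reducible set, and $g$ is removable, then $N\ominus g$
is a network with fewer vertices than $N$.
\end{lemma}

\begin{proof}
Since $N$ is simple, the two neighbours in $N-g$ of a suppressed vertex are distinct,
and neither is an endpoint of $g$. Thus $N\ominus g$ has no loops and has at
least two vertices. It remains to check that it is $3$-edge-connected.

Suppose that $S'$ is a non-empty set of vertices of $N\ominus g$, with $t\notin S'$,
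that has at most two boundary edges. Form $S\subseteq U$ by adding to $S'$ each
suppressed vertex both of whose neighbours in $N-g$ belong to $S'$.
Then $S$ has at most two boundary edges in $N-g$. Hence, in $N$, we have
$g\in\pd S$ and $|\pd S|=3$. The endpoint of $g$ in $S$ is a suppressed vertex,
so that $|S|\ge2$. As $S$ is not reducible, $S=U$. But then $t$ has degree $3$
and is incident to $g$, contrary to assumption.
\end{proof}

For a cycle $C$ through $t$, let $j(C)$ be the number of edges outside $C$ that join
two vertices of $C$ lying in $U$. With $m=m(C)$ and $j=j(C)$, we put
\[
\beta(C)=j\phi+(m-2j)x .
\]
Since $2j\le m$ and $2x<\phi$,
\begin{equation}\label{eq:beta}
\beta(C)\le\tfrac12\phi\, m(C).
\end{equation}

\begin{lemma}\label{lem:average}
Let $N$ be simple with no reducible set, let $A$ be a non-empty set of edges incident
to $t$, and let $D$ be a non-empty set of removable edges with $D\cap A=\varnothing$.
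Suppose that every cycle $C$ containing $A$ has at least $\beta(C)$ edges in $D$.
Then $Z_N(A)\ge Z_{N\ominus g}(A)$ for some $g\in D$.
\end{lemma}

\begin{proof}
The cycles of $N\ominus g$ containing $A$ are in one--one correspondence with the
cycles $C$ of $N$ that contain $A$ but not $g$. Under this correspondence the weight of
$C$ is multiplied by $\phi^{i(g,C)}$, where $i(g,C)$ is the number of endpoints of
$g$ that lie both on $C$ and in $U$. Hence,
\[
\sum_{g\in D}\bigl(Z_{N\ominus g}(A)-Z_N(A)\bigr)
=\sum_{C\supseteq A}x^{m(C)}
\Biggl(\,\sum_{g\in D\sm C}\bigl(\phi^{i(g,C)}-1\bigr)-|C\cap D|\Biggr).
\]
Each of the $m(C)$ vertices of $C$ in $U$ is incident to exactly one edge outside
$C$. Among the edges outside $C$, there are therefore $j(C)$ with $i(g,C)=2$, and
$m(C)-2j(C)$ with $i(g,C)=1$. By \eqref{eq:x}, the inner sum is at most $\beta(C)$.
Thus the right side is non-positive, and so is some term on the left.
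\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:network}]
(a) We use induction on $|U|$. If $|U|=1$, then $N$ consists of three parallel edges,
and $Z_N(A)=x$. Let $|U|\ge2$. By Lemma \ref{lem:contract} and the induction
hypothesis, we may assume that there is no reducible set.
The graph $N$ is simple, since a pair of vertices joined by parallel edges would have
at most two boundary edges.

Suppose that $N$ has a triangle, with vertex-set $T$, and let $W$ be the set of the
remaining vertices. Then $|\pd T|=|\pd W|=3$. If $|W|\ge2$, whichever of $T$ and $W$
does not contain $t$ is reducible. Therefore $N=K_4$, and $Z_N(A)=x^2+x^3=x$.

Suppose next that $N$ has no triangle, and let $D$ be the set of edges not incident
to $t$. A cycle $C$ containing $A$ has $m=m(C)\ge3$, and exactly $m-1$ of its edges
lie in $D$. We check that $\beta(C)\le m-1$.
\begin{enumerate}
\item If $m\in\{3,4\}$, then $C$ has length at most $5$, and a chord would create a
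triangle. Hence $j(C)=0$, and $\beta(C)=mx<m-1$ since $x<\frac23$.
\item If $m=5$, then $j(C)\le2$, and $\beta(C)\le2\phi+x=3\phi-1<4$.
\item If $m\ge6$, then $\beta(C)<\frac56m\le m-1$, by \eqref{eq:beta} and the fact
that $\phi<\frac53$.
\end{enumerate}
By Lemma \ref{lem:average}, $Z_N(A)\ge Z_{N\ominus g}(A)$ for some $g\in D$.
By Lemma \ref{lem:remove}, $N\ominus g$ is a smaller network, and $t$ has degree $3$
in it. The induction hypothesis gives $Z_N(A)\ge x$.

\smallskip\noindent
(b) Let $A=\{e\}$. If $t$ has degree $3$, as it does when $|U|=1$, the claim is
implied by part (a). We proceed by induction on $|U|$, and assume that $t$ has
degree at least $4$. By Lemma \ref{lem:contract} and part (a), we may assume
also that there is no reducible set. As above, no two vertices of $U$ are joined
by parallel edges.

Suppose that some $b\in U$ is joined to $t$ by two or more edges. If $e$ is one of
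them, then $e$ lies in a cycle of length $2$, which has weight $x$. If not, consider the
smaller network $N'=N/\{b,t\}$, in which the new vertex is distinguished.
A cycle of $N'$ containing $e$ either is a cycle of $N$, or contains the third edge at
$b$. In the second case it extends in two ways to a cycle of $N$, and its total
weight is thereby multiplied by $2x>1$. Hence $Z_N(A)\ge Z_{N'}(A)\ge x$.

In the remaining case, $N$ is simple and every edge is removable. Let $D$ be the set
of all edges except $e$. A cycle $C$ containing $e$ has $m(C)$ edges in $D$, and
$\beta(C)\le m(C)$ by \eqref{eq:beta}. Lemmas \ref{lem:remove} and
\ref{lem:average} complete the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $h$ be an edge of $G$ with endpoints $v$ and $v'$, and let $n\ge1$.
In the graph $G_n$ centred at $v$, subdivide $h$ by a new vertex $a$, and join $a$
to $t$ by a new edge $e$. The result is a network $N$. Indeed, a non-empty set $S$
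not containing $t$ either equals $\{a\}$, or has at least as many boundary edges in
$N$ as $S\sm\{a\}$ has in $G$.

A cycle of $N$ containing $e$ consists of $e$, one half of $h$, and a SAW of $G_n$
from $v$ or $v'$ to $t$. If this SAW has $\ell$ steps, then $\ell\ge n$ and the
cycle has weight $x^{\ell+1}$. By Theorem \ref{thm:network}(b),
\[
\sum_{\ell\ge n}\bigl(\s_\ell(v)+\s_\ell(v')\bigr)x^\ell\ge1,\qquad n\ge1 .
\]
The series is therefore divergent, and $\ol\mu(G)\ge1/x=\phi$. The last statement of
the theorem follows from Theorem \ref{thm:conn} and the example of the ladder.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We prove the first inequality in four steps, and the second in a fifth.
On increasing $c$ if necessary, we may assume that $\De\ge4$. Let $G=(V,E)\in\sG_\De$
and $v\in V$, and put $s=\De^{-1/2}\le\frac12$.

Let $P$ be the transition operator of simple random walk, acting on the real Hilbert
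space $\ell^2(V)$, and let $\nu$ be its spectral measure at $v$. By transitivity, for
any bounded Borel function $f$ on $[-1,1]$, every diagonal entry of $f(P)$
equals $\int f\,d\nu$. Since $G$ is simple,
\begin{equation}\label{eq:second}
\int\theta^2\,d\nu(\theta)=P^2(v,v)=s^2 .
\end{equation}
Since $G$ is infinite and connected, it has no non-zero harmonic function in
$\ell^2(V)$, and so $\nu(\{1\})=0$.
For $z\in(0,1)$, let $\Gamma=(I-zP)^{-1}$ and $\gamma=\Gamma(v,v)\ge1$.
By bounded convergence,
\begin{equation}\label{eq:gamma}
(1-z)\gamma=\int\frac{1-z}{1-z\theta}\,d\nu(\theta)\to0\qquad\text{as }z\uparrow1 .
\end{equation}
For an operator $B$ and a SAW $\om$ with vertices $\om_0,\dots,\om_n$, we write
$B[\om]$ for the matrix $(B(\om_i,\om_j):0\le i,j\le n)$.

\smallskip\noindent
\emph{Step 1: loop-erasure.}
We have that
\begin{equation}\label{eq:lerw}
\frac1{1-z}=\sum_{n\ge0}\ \sum_{\om\in\Sigma_n(v)}(z/\De)^n\det\Gamma[\om].
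\end{equation}
This is the standard formula for loop-erased walk (see \cite[Chap.\ 9]{LL}),
and we recall its proof. Give each $k$-step walk the weight $(z/\De)^k$, so that the
walks from $v$ have total weight $1/(1-z)$. Cut such a walk at its last visit to
$\om_0=v$, let $\om_1$ be its next vertex, cut at the last visit to $\om_1$, and so on.
The walk is thus represented uniquely by a SAW $\om$ together with, for each $i$,
a closed walk from $\om_i$ that avoids $\om_0,\dots,\om_{i-1}$.
Let $\Gamma_i(u,w)$ be the total weight of the walks from $u$ to $w$ that avoid
$\om_0,\dots,\om_{i-1}$. Then $\Gamma_0=\Gamma$, and
\[
\Gamma_{i+1}(u,w)=\Gamma_i(u,w)
-\frac{\Gamma_i(u,\om_i)\Gamma_i(\om_i,w)}{\Gamma_i(\om_i,\om_i)} .
\]
The numbers $\Gamma_i(\om_i,\om_i)$ are therefore the pivots in Gaussian elimination
for $\Gamma[\om]$, and their product is $\det\Gamma[\om]$. This proves \eqref{eq:lerw}.

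\smallskip\noindent
\emph{Step 2: the top of the spectrum.}
Define the non-negative functions
\[
R(\theta)=|\theta|+\frac{\theta^2}{s},\qquad
\Psi(\theta)=\frac{1(\theta>1-s)}{1-z\theta},
\]
and use the same letters for the operators $R(P)$ and $\Psi(P)$. We have that
$(1-z\theta)^{-1}\le1+R(\theta)+\Psi(\theta)$ on $[-1,1]$. This is clear for
$\theta\le0$ and for $\theta>1-s$, and otherwise it follows from
$(1-\theta)^{-1}=1+\theta+\theta^2/(1-\theta)$. Hence $\Gamma\le I+R+\Psi$ as quadratic
forms. By \eqref{eq:second} and the Cauchy--Schwarz inequality, the diagonal entries
of $R$ are at most $2s$. For symmetric matrices $B\ge I$ and $B'\ge0$,
\[
\det(B+B')\le\det B\cdot\exp\bigl(\operatorname{tr}(B^{-1}B')\bigr)
\le\det B\cdot\exp(\operatorname{tr}B').
\]
Consequently,
\begin{equation}\label{eq:det}
\det\Gamma[\om]\le\re^{2s(n+1)}\det\bigl(I+\Psi[\om]\bigr),\qquad\om\in\Sigma_n(v).
\end{equation}

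For $u\in V$, let $\psi_u=\Psi^{1/2}1_u\in\ell^2(V)$, so that
$\langle\psi_u,\psi_w\rangle=\Psi(u,w)$. By \eqref{eq:second},
$\nu((1-s,1])\le4s^2$. Since $(1-\theta)\Psi(\theta)\le1(\theta>1-s)$, we find for
every $u\in V$ that
\begin{align}
\frac1\De\sum_{w\sim u}\|\psi_w-\psi_u\|^2
&=2\int(1-\theta)\Psi(\theta)\,d\nu(\theta)\le8s^2,\label{eq:var}\\
\Bigl\|\frac1\De\sum_{w\sim u}(\psi_w-\psi_u)\Bigr\|^2
&=\int(1-\theta)^2\Psi(\theta)\,d\nu(\theta)\le4s^3,\label{eq:drift}
\end{align}
where the sums are over the neighbours $w$ of $u$. By \eqref{eq:var},
$\|\psi_w-\psi_u\|^2\le8$ for each such $w$.

\smallskip\noindent
\emph{Step 3: a moment estimate.}
Let $X_0=v,X_1,\dots$ be simple random walk on $G$. Enlarge $\ell^2(V)$ by adjoining
orthonormal vectors $\xi_0,\xi_1,\dots$, each orthogonal to $\ell^2(V)$.
Let $Q_n$ be the orthogonal projection onto the orthogonal complement of
$\{\psi_{X_i}+\xi_i:i<n\}$, and let $\eps_n=\|Q_n\psi_{X_n}\|^2$.
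The vector $Q_n(\psi_{X_n}+\xi_n)$ is the orthogonal sum of $Q_n\psi_{X_n}$ and
$\xi_n$. It follows that the vectors $\psi_{X_i}+\xi_i$, $i\le n$, have Gram
determinant $\prod_{i\le n}(1+\eps_i)$, and that
\begin{equation}\label{eq:update}
\|Q_{n+1}\psi_{X_n}\|^2=\eps_n-\frac{\eps_n^2}{1+\eps_n}=\frac{\eps_n}{1+\eps_n}.
\end{equation}
Let
\[
M_n=\Bigl(1+\frac{\eps_n}s\Bigr)\prod_{i<n}(1+\eps_i).
\]
If $(X_0,\dots,X_n)$ is a SAW $\om$, the above Gram matrix is $I+\Psi[\om]$, so that
\begin{equation}\label{eq:gram}
\det\bigl(I+\Psi[\om]\bigr)\le M_n .
\end{equation}
Note also that $M_0=1+\Psi(v,v)/s\le2\gamma/s$.

Put $\eta=1/\log\De\in(0,1)$ and $q=1+\eta$. We shall prove that
\begin{equation}\label{eq:moment}
\EE(M_n^q)\le\re^{\kappa sn}M_0^q,\qquad n\ge0,
\end{equation}
for an absolute constant $\kappa$. Introduce one further real coordinate, and consider
the vectors
\[
a=\bigl(1,\ s^{-1/2}Q_{n+1}\psi_{X_n}\bigr),\qquad
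b=\bigl(0,\ s^{-1/2}Q_{n+1}(\psi_{X_{n+1}}-\psi_{X_n})\bigr).
\]
Then $\|a+b\|^2=1+\eps_{n+1}/s$ and, by \eqref{eq:update},
\[
(1+\eps_n)\|a\|^2=1+\eps_n+\frac{\eps_n}s\le(1+s)\Bigl(1+\frac{\eps_n}s\Bigr).
\]
Therefore,
\begin{equation}\label{eq:rec}
M_{n+1}\le(1+s)\,r\,M_n,\qquad\text{where } r=\|a+b\|^2/\|a\|^2 .
\end{equation}
Write $\EE_n$ for expectation conditional on $X_0,\dots,X_n$. These variables
determine $a$ and $Q_{n+1}$. By \eqref{eq:var}--\eqref{eq:drift},
\[
\EE_n\|b\|^2\le8s,\qquad\|\EE_nb\|\le2s,\qquad\|b\|^2\le8/s .
\]
Since $\|a\|\ge1$, we have $\EE_n(r-1)\le12s$ and $|r-1|\le2\|b\|+\|b\|^2$.

If $\|b\|\le1$, then by the convexity of $r^q$ as a function of $q$,
\[
r^q\le(1-\eta)r+\eta r^2=1+q(r-1)+\eta(r-1)^2\le1+q(r-1)+9\|b\|^2 .
\]
If $\|b\|>1$, then $r\le4\|b\|^2\le32/s$. Since $s^{-\eta}=\sqrt\re$, this gives
$r^q\le128\sqrt\re\,\|b\|^2\le212\|b\|^2$, while $1+q(r-1)\ge-1\ge-\|b\|^2$.
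In either case,
\[
r^q\le1+q(r-1)+213\|b\|^2 .
\]
Hence $\EE_n(r^q)\le1+1728s$. By \eqref{eq:rec}, inequality \eqref{eq:moment} holds
with $\kappa=1730$.

\smallskip\noindent
\emph{Step 4: counting SAWs.}
The probability that $(X_0,\dots,X_n)$ is self-avoiding equals $\s_n(v)\De^{-n}$.
By \eqref{eq:gram}, \eqref{eq:moment}, and H\"older's inequality,
\[
\sum_{\om\in\Sigma_n(v)}\De^{-n}\det\bigl(I+\Psi[\om]\bigr)
\le\frac{2\gamma}s\,\re^{\kappa sn}\bigl(\s_n(v)\De^{-n}\bigr)^{1-1/q},
\]
where $1-1/q=1/(1+\log\De)$. On combining this with \eqref{eq:lerw} and
\eqref{eq:det}, we obtain
\[
\frac1{(1-z)\gamma}\le\frac{2\re^{2s}}s\sum_{n\ge0}\re^{(\kappa+2)sn}
\bigl(\s_n(v)\De^{-n}\bigr)^{1/(1+\log\De)} .
\]
The right side does not depend on $z$, and is therefore infinite by \eqref{eq:gamma}.
By the root test,
\[
\mu(G)\ge\De\exp\bigl\{-(\kappa+2)s(1+\log\De)\bigr\}
\ge\De-2(\kappa+2)\sqrt\De\log\De ,
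\]
which is the first inequality of the theorem.

\smallskip\noindent
\emph{Step 5: an example.}
Let $G\in\sG_\De$ be the Cartesian product of $K_{\De-1}$ and $\ZZ$.
The number of $k$-step SAWs from a given vertex that stay in its copy of $K_{\De-1}$ is
\[
\tau_k=\prod_{i=2}^{k+1}(\De-i)\le\De^k\re^{-k^2/(2\De)},\qquad0\le k\le\De-2 .
\]
Let $T(y)=\sum_k\tau_ky^k$ for $y>0$. Every SAW of $G$ is a sequence of such SAWs
separated by single steps in the direction of $\ZZ$, and there are at most two choices
for each separating step. Thus $\sum_n\s_n(v)y^n<\oo$ if $2yT(y)<1$.

For large $\De$, take $y=\re^\delta/\De$ where $\delta=\sqrt{(\log\De-4)/\De}$. Then
\[
T(y)\le\re^{\delta^2\De/2}\sum_{k\in\ZZ}\re^{-(k-\delta\De)^2/(2\De)}
\le\re^{-2}\sqrt\De\,\bigl(1+\sqrt{2\pi\De}\bigr).
\]
Hence $2yT(y)\le2\re^{-2}\sqrt{2\pi}+o(1)$, and this is smaller than $1$ when $\De$ is
large. We conclude that
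\[
\mumin(\De)\le\mu(G)\le\De\re^{-\delta}=\De-(1-o(1))\sqrt{\De\log\De}. \qedhere
\]
\end{proof}

\end{document}
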